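\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hind}{h-ind}
\DeclareMathOperator{\Bor}{Bor}
\newcommand{\hchi}{\operatorname{h-\chi}}
\newcommand{\bx}{\mathbin{\square}}

\title{Hedetniemi's property of a graph is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph $K$ is multiplicative if a homomorphism $G\times H\to K$ exists only when $G$ or $H$ maps to $K$. Hedetniemi's conjecture claimed this property for complete graphs, and its refutation left the problem of describing the graphs that do have it. We prove that no algorithm decides whether a finite graph is multiplicative, even if the graph is $3$-colorable. The proof uses Borsuk graphs of nonpositively curved cube complexes with a free involution. The same method gives, for every $n\ge 3$, a multiplicative graph whose chromatic number and homological chromatic number both equal $n$. It also gives multiplicative graphs that are not strongly multiplicative.
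\end{abstract}

\maketitle

\section{Introduction}

Write $G\to K$ if there is a graph homomorphism from $G$ to $K$. A finite graph $K$ is called \emph{multiplicative} if, for all finite graphs $G$ and $H$,
\begin{equation}
\label{equation:mult}
G\times H\to K\quad\Longrightarrow\quad G\to K\ \text{ or }\ H\to K,
\end{equation}
where $G\times H$ is the categorical product. Hedetniemi's conjecture \cite{hedetniemi} says that every complete graph $K_n$ is multiplicative. This holds for $n\le 3$ by the work of El-Zahar and Sauer \cite{es}. Shitov \cite{shitov} refuted it for large $n$, and Tardif \cite{tardif2023} for all $n\ge4$. This year Raanes \cite{raanes} showed, by equivariant topology, that two graphs of arbitrarily large chromatic number can have a $4$-colorable product.

These results settle the case of complete graphs. The general problem is to tell which graphs satisfy \eqref{equation:mult}. Its study goes back to Ne\v set\v ril and Pultr \cite{np} and to H\"aggkvist, Hell, Miller and Neumann-Lara \cite{hhmn}; see \cite{zhu} for a survey and \cite{dmss} for a recent statement of the question. The known multiplicative graphs include odd cycles \cite{hhmn}, circular cliques $K_{p/q}$ with $p/q<4$ \cite{tardif2005}, graphs without $4$-cycles \cite{wrochna2017}, graphs with each edge in at most one $4$-cycle, and third powers of graphs of girth greater than $12$ \cite{tw}. Our main result, Theorem~\ref{theorem:main}, shows that this list cannot be completed to an effective characterization:
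\begin{quote}
\emph{There is no algorithm that decides whether a given finite connected graph is multiplicative.}
\end{quote}
Note that for any particular $G$ and $H$ the implication \eqref{equation:mult} is a finite check. So the size of the smallest counterexample for $K$ has no computable bound in terms of the size of $K$. The problem stays undecidable among graphs that map to any fixed odd cycle, see Corollary~\ref{corollary:cycles}.

A proof of undecidability needs a large supply of multiplicative graphs, and we get it from topology. Matsushita \cite{matsushita} and Wrochna \cite{wrochna2019} related \eqref{equation:mult} to products of polyhedra with free involutions. Daneshpajouh, Karasev and Volovikov \cite{dkv} proved that the homological index of such a product is the minimum of the indices of the factors. Hence the \emph{homological chromatic number} $\hchi$, a lower bound for $\chi$, obeys Hedetniemi's formula. We show in Theorem~\ref{theorem:high} that the implication \eqref{equation:mult} itself also survives at every level of this invariant, with a different target in place of $K_n$:
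\begin{quote}
\emph{For every $n\ge3$ there is a multiplicative graph $K$ with $\hchi(K)=\chi(K)=n$.}
\end{quote}
To our knowledge, no multiplicative graph with $\hchi>3$ was known before. The examples come from Theorem~\ref{theorem:hyperbolic}, which gives a multiplicative graph for every sufficiently subdivided nonpositively curved cube complex with a free involution and a hyperbolic fundamental group.

Our starting point is the covering space method of Wrochna \cite{wrochna2017} and of Tardif and Wrochna \cite{tw}. In that method a homomorphism from a product gives two commuting subgroups of a free group, and the case of a trivial subgroup is handled by medians in a tree. In Section~\ref{section:borsuk} we carry this over to CAT(0) cube complexes. There a new case appears, in which the two subgroups span a product of two trees. In Sections~\ref{section:complex} and~\ref{section:undecidable} we build a square complex in which such a product can violate \eqref{equation:mult} exactly when a given instance of Post's correspondence problem has a solution.

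Tardif and Wrochna \cite{tw} observed that the earlier proofs of multiplicativity all establish a stronger property, which they called strong multiplicativity. Our construction separates the two notions, see Corollary~\ref{corollary:strong}. We do not treat directed graphs or the mapping index of a product here.

\section{Borsuk graphs of cube complexes}
\label{section:borsuk}

\subsection{Definition of the Borsuk graph}

Graphs are finite and simple unless stated otherwise; trees and their products may be infinite. A cube complex is \emph{nonpositively curved} if the link of every vertex is a flag simplicial complex, and it is \emph{CAT(0)} if it is also simply connected. For a square complex with bipartite links, nonpositive curvature means that the links have no multiple edges. The fundamental group of a finite nonpositively curved complex is torsion-free \cite{bh}.

We use the following standard facts about a CAT(0) cube complex, see \cite{sageev}.
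\begin{enumerate}[label=(C\arabic*)]
\item Every hyperplane splits the vertices into two \emph{halfspaces}. The edge distance between two vertices is the number of hyperplanes separating them, and a geodesic edge path crosses no hyperplane twice.
\item Two hyperplanes \emph{cross}, that is, pass through a common square, if and only if all four intersections of their halfspaces are nonempty. Two vertices lie in a common cube if and only if the hyperplanes separating them pairwise cross.
\item Choose one halfspace of every hyperplane, so that the chosen halfspaces pairwise intersect and all but finitely many of them contain a given vertex. Then they have exactly one common vertex.
\end{enumerate}

For vertices of any cube complex write $x\approx y$ if they lie in a common cube; in particular $x\approx x$. Call a map between the vertex sets of two cube complexes \emph{short} if it preserves $\approx$. A graph is regarded as a one-dimensional cube complex.

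\begin{definition}
Let $X$ be a finite cube complex with a free cubical involution $\tau$, such that $x\not\approx\tau x$ for all vertices $x$. The \emph{Borsuk graph} $\Bor(X)$ has the same vertices as $X$, and $x$ is adjacent to $y$ if $x\approx\tau y$.
\end{definition}

This is a cubical version of a known construction for simplicial complexes and posets, see \cite{csorba,dkv}. An equivariant short map $X\to X'$ is a homomorphism $\Bor(X)\to\Bor(X')$. Every $x$ is adjacent to $\tau x$, so $\Bor(X)$ has an edge, and it is connected if $X$ is.

\begin{example}
\label{example:prism}
For a graph $Q$, let $\widehat Q$ be the double cover $Q\times K_2$ with its deck involution. Then $\Bor(\widehat Q)$ is the prism $Q\bx K_2$, which consists of two copies of $Q$ with corresponding vertices joined. If $Q$ has an edge, its prism has the same chromatic number and the same odd girth as $Q$.
\end{example}

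Let $X$ be connected and nonpositively curved, with a free cubical involution $\tau$. The group $\Gamma=\pi_1(X/\tau)$ acts freely on the universal cover $\widetilde X$. Each $\gamma\in\Gamma$ has a \emph{parity} $|\gamma|\in\mathbb Z/2$, defined by the condition that $\gamma$ covers $\tau^{|\gamma|}$.

\begin{definition}
A finite connected nonpositively curved cube complex $X$ with a free cubical involution is \emph{admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item there is no chain $x_0\approx x_1\approx x_2\approx x_3\approx\gamma x_0$ in $\widetilde X$ with $\gamma\ne1$ even;
\item no element of $\Gamma$ exchanges the two halfspaces of a hyperplane.
\end{enumerate}
\end{definition}

Condition (A1) implies $x\not\approx\tau x$, since the square of an odd element is even and nontrivial. By Haglund's theorem \cite{haglund}, condition (A2) implies that every $\gamma\ne1$ acts as a nontrivial translation on some bi-infinite geodesic edge path.

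Both conditions can be achieved by cubical subdivision. One subdivision gives (A2), see \cite{haglund}. Repeated subdivision gives (A1), because the cubes shrink while the lengths of noncontractible loops stay bounded from below.

\subsection{Lifting a homomorphism from the product}
\label{subsection:lifting}

If \eqref{equation:mult} fails for a graph $K$ with an edge, then it fails for some components of $G$ and $H$, and these are not bipartite. So in this section $G$ and $H$ are connected and non-bipartite.

Let $\widetilde G$ be the universal covering tree of $G$, let $\varepsilon:V(\widetilde G)\to\mathbb Z/2$ be a proper $2$-coloring, and let $\Gamma_G$ be the deck group. An element of $\Gamma_G$ is \emph{odd} if it exchanges the two colors. The even elements form a subgroup $\Gamma_G^0$ of index two. With the same notation for $H$, put
\[
P=\{(u,v)\in\widetilde G\times\widetilde H:\varepsilon(u)=\varepsilon(v)\},\qquad
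\Pi=\{(g,h)\in\Gamma_G\times\Gamma_H:|g|=|h|\}.
\]
The graph $P$ is a connected component of the categorical product $\widetilde G\times\widetilde H$. The group $\Pi$ acts on it, and the parity of $(g,h)\in\Pi$ is defined as $|g|$.

When a group with parities acts on the domain of a map $f$ to $X$, call $f$ \emph{antipodal} if $f(gu)=\tau^{|g|}f(u)$ for all $g$ and $u$. An antipodal short map $f:\widetilde G\to X$ gives $G\to\Bor(X)$. Indeed, $\tau^{\varepsilon(u)}f(u)$ depends only on the image $\bar u$ of $u$ in $G$, and it takes adjacent vertices to adjacent vertices of $\Bor(X)$.

\begin{lemma}
\label{lemma:lift}
Let $X$ be admissible and $G\times H\to\Bor(X)$. Then there are a parity-preserving homomorphism $\rho:\Pi\to\Gamma$ and a $\rho$-equivariant short map $\Phi:P\to\widetilde X$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the given homomorphism. Then $\psi(u,v)=\tau^{\varepsilon(u)}\varphi(\bar u,\bar v)$ is an antipodal short map $P\to X$. If $x\approx y$ in $X$, then for each lift $\tilde x$ there is a lift $\tilde y\approx\tilde x$, and it is unique by (A1). So the image of a walk in $P$ lifts uniquely once its first vertex is lifted. By (A1), closed walks of length at most $4$ have closed lifts.

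Let us show that every closed walk in $P$ has a closed lift. The walk lies in $S\times T$ for some finite subtrees $S\subset\widetilde G$ and $T\subset\widetilde H$. Suppose $S$ has more than one edge. Take a leaf $u$ of $S$, its neighbor $u'$, and another neighbor $u''$ of $u'$ in $S$. Replace each vertex $(u,v)$ of the walk by $(u'',v)$. The preceding and the following vertices have first coordinate $u'$, so each replacement changes the walk by a closed walk of length $4$. This does not affect whether the lift is closed. In this way we shrink $S$, and then $T$, to a single edge. The walk then runs along one edge of $P$, and its lift is closed.

Thus $\psi$ lifts to a short map $\Phi$. For $\pi\in\Pi$, the map $\Phi\circ\pi$ is a short lift of $\tau^{|\pi|}\circ\psi$. By uniqueness of lifts it equals $\rho(\pi)\circ\Phi$ for a unique $\rho(\pi)\in\Gamma$, which has the parity of $\pi$. Uniqueness also shows that $\rho$ is a homomorphism.
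\end{proof}

\subsection{Medians}

Let $x_1,\dots,x_m$ be vertices of a CAT(0) cube complex, with $m$ odd. For every hyperplane choose the halfspace that contains $x_i$ for more than half of the indices $i$. By (C3) these halfspaces determine a vertex $\mu(x_1,\dots,x_m)$, the \emph{median}. The median is symmetric in its arguments and commutes with automorphisms. For trees, the next lemma appears in \cite{tw}.

\begin{lemma}
\label{lemma:median}
If $x_i\approx y_i$ for all $i$, then $\mu(x_1,\dots,x_m)\approx\mu(y_1,\dots,y_m)$.
\end{lemma}

\begin{proof}
Otherwise, by (C2), the two medians are separated by two hyperplanes that do not cross. Their halfspaces containing the first median are then nested, say $W\subset W'$. More than half of the $x_i$ lie in $W$, and more than half of the $y_i$ lie outside $W'$. So for some $i$ both hyperplanes separate $x_i$ from $y_i$, which contradicts (C2).
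\end{proof}

The following lemma is our only way to pass from the product to a factor.

\begin{lemma}
\label{lemma:factor}
Let $\Pi$ act on a CAT(0) cube complex $C$. Assume that there are an equivariant short map $\Phi:P\to C$ and an antipodal short map $p:C\to X$.
\begin{enumerate}[label=(\alph*)]
\item If $1\times\Gamma_H^0$ acts trivially on $C$, then $G\to\Bor(X)$. If $\Gamma_G^0\times1$ acts trivially, then $H\to\Bor(X)$.
\item If the image of $\Pi$ in $\operatorname{Aut}(C)$ is generated by one element $\gamma$, which acts as a nontrivial translation on a bi-infinite geodesic, then $G\to\Bor(X)$ or $H\to\Bor(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By symmetry it suffices to prove the first claim. The action factors through the surjection $\Pi\to\Gamma_G$. For a vertex $y$ of $H$ and a vertex $u$ of $\widetilde G$, put $f_y(u)=\Phi(u,v)$, where $v$ is a lift of $y$ with $\varepsilon(v)=\varepsilon(u)$. Such lifts exist and form one orbit of $\Gamma_H^0$. Hence $f_y$ is well defined and $\Gamma_G$-equivariant. If $yy'$ and $uu'$ are edges, then $f_y(u)\approx f_{y'}(u')$.

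Take an odd cycle $y_1\dots y_m$ in $H$ and put $f(u)=\mu(f_{y_1}(u),\dots,f_{y_m}(u))$. For an edge $uu'$, Lemma~\ref{lemma:median} gives
\[
f(u)\approx\mu\bigl(f_{y_2}(u'),\dots,f_{y_m}(u'),f_{y_1}(u')\bigr)=f(u').
\]
So $p\circ f:\widetilde G\to X$ is short and antipodal.

(b) Let $\pi\in\Pi$ act as $\gamma^{n(\pi)}$. Since $p$ is antipodal, the parity of $\pi$ is determined by its action on $C$. As $\Pi$ has odd elements, we get $p\circ\gamma=\tau\circ p$ and $n(\pi)\equiv|\pi|\pmod 2$. Therefore
\[
\lambda(g)=\tfrac12 n(g^2,1),\qquad \nu(h)=\tfrac12n(1,h^2)
\]
are integers, and $n(g,h)=\lambda(g)+\nu(h)$ on $\Pi$.

Fix an odd $h\in\Gamma_H$. Then $\lambda(g)=n(g,h^i)-i\nu(h)$ for every integer $i\equiv|g|\pmod2$, which shows that $\lambda:\Gamma_G\to\mathbb Z$ is a homomorphism. The same holds for $\nu$. Both take even values on even elements, and $\lambda(g)+\nu(h)$ is odd when $g$ and $h$ are odd. So one of them preserves parity, and we may assume it is $\lambda$.

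Fix an edge $v_0v_1$ of $\widetilde H$ with $\varepsilon(v_i)=i$, and an odd $g_0\in\Gamma_G$. Define two short maps $\widetilde G\to C$ by
\[
f_0(u)=\Phi(u,v_{\varepsilon(u)}),\qquad f_1(u)=\gamma^{-\lambda(g_0)}f_0(g_0u).
\]
For even $g$ we have $f_0(gu)=\gamma^{\lambda(g)}f_0(u)$. Hence $f_1$ does not depend on the choice of $g_0$, and
\[
f_i(gu)=\gamma^{\lambda(g)}f_{i+|g|}(u)\qquad\text{for all } g\in\Gamma_G,\ i\in\mathbb Z/2.
\]

Let $(z_k)_{k\in\mathbb Z}$ be the geodesic translated by $\gamma$. For vertices $x$ and $y$, the median $\mu(x,y,z_k)$ is constant for large $k$, because finitely many hyperplanes separate $x$ from $y$ and the geodesic crosses each at most once. Denote this value by $x\vee y$. The operation $\vee$ is commutative, commutes with $\gamma$, and preserves $\approx$ by Lemma~\ref{lemma:median}. So $f(u)=f_0(u)\vee f_1(u)$ is short and satisfies $f(gu)=\gamma^{\lambda(g)}f(u)$. Since $\lambda$ preserves parity, $p\circ f$ is antipodal.
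\end{proof}

\subsection{Complexes with hyperbolic fundamental group}

In the situation of Lemma~\ref{lemma:lift}, put
\begin{equation}
\label{equation:groups}
E=\rho(\Pi),\qquad A=\rho(\Gamma_G^0\times1),\qquad B=\rho(1\times\Gamma_H^0).
\end{equation}
The subgroups $A$ and $B$ are normal in $E$ and commute with each other.

\begin{lemma}
\label{lemma:centralizer}
Let $X$ be admissible and $G\times H\to\Bor(X)$. If neither $G$ nor $H$ maps to $\Bor(X)$, then $A$ and $B$ are nontrivial, and some nontrivial element of $A\cup B$ has a noncyclic centralizer in $\Gamma$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma:factor} to the covering $\widetilde X\to X$. By part (a), $A$ and $B$ are nontrivial. By part (b) and Haglund's theorem, $E$ is not cyclic.

Suppose all nontrivial elements of $A\cup B$ have cyclic centralizers. Since $B$ centralizes a nontrivial element of $A$, it is infinite cyclic. Since $B$ is normal in $E$, a subgroup of index at most two in $E$ centralizes its generator, and so is cyclic. Thus $E$ is torsion-free and virtually cyclic, hence cyclic. This is a contradiction.
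\end{proof}

\begin{theorem}
\label{theorem:hyperbolic}
If $X$ is admissible and $\pi_1(X/\tau)$ is Gromov hyperbolic, then $\Bor(X)$ is multiplicative.
\end{theorem}

\begin{proof}
In a torsion-free hyperbolic group every nontrivial element has a cyclic centralizer \cite[Chapter III.$\Gamma$.3]{bh}. Now use Lemma~\ref{lemma:centralizer}.
\end{proof}

\section{Multiplicative graphs of large homological chromatic number}
\label{section:high}

We recall the definitions from \cite{matousek,dkv}. For a polyhedron $X$ with a free involution, let $w\in H^1(X/\tau;\mathbb F_2)$ be the class of the double cover. The \emph{homological index} $\hind X$ is the largest $d$ with $w^d\ne0$. It does not decrease under equivariant maps.

The \emph{box complex} $\mathcal B(K)$ of a graph $K$ has the simplices $V_1\times\{1\}\cup V_2\times\{2\}$, where every vertex of $V_1$ is adjacent to every vertex of $V_2$, and each $V_i$ has a common neighbor. The involution exchanges $1$ and $2$. One has
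\[
\hchi(K):=\hind\mathcal B(K)+2\le\chi(K).
\]

\begin{theorem}
\label{theorem:high}
For every $n\ge3$ there is a connected multiplicative graph $K$ with
\[
\hchi(K)=\chi(K)=n.
\]
\end{theorem}

\begin{proof}
For $n=3$ take $K_3$. Let $d=n-2\ge2$. The strict hyperbolization of Charney and Davis \cite[Section 7]{cd}, applied to $\mathbb RP^d$, gives a closed aspherical $d$-manifold $M$ with hyperbolic fundamental group $\Gamma$ and a map $M\to\mathbb RP^d$ of nonzero degree modulo $2$. By Lafont and Ruffoni \cite[Theorem 1.2]{lr}, a subgroup of finite index in $\Gamma$ is the fundamental group of a finite nonpositively curved cube complex. A hyperbolic group with such a subgroup itself acts properly and cocompactly on a CAT(0) cube complex, see \cite[Lemma 7.14]{wise2021} or the criterion of \cite{bw}. The action is free because $\Gamma$ is torsion-free.

So $M$ is homotopy equivalent to a finite nonpositively curved cube complex. Let $X$ be its double cover induced from $S^d\to\mathbb RP^d$. Then $\hind X=d$, the complex $X$ is connected, and there is an equivariant map $X\to S^d$.

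Cover $S^d$ by $d+2$ closed sets without antipodal pairs, for example by the radial projections of the facets of a regular simplex. Let $F_1,\dots,F_{d+2}$ be their preimages in $X$. Subdivide $X$ until it is admissible and no cube meets both $F_i$ and $\tau F_i$ for any $i$. Then $K=\Bor(X)$ is multiplicative by Theorem~\ref{theorem:hyperbolic}. The vertices in each $F_i$ are independent, so $\chi(K)\le d+2$.

For a cube of $X$ with vertex set $V$, the set $V\times\{1\}\cup\tau V\times\{2\}$ is a simplex of $\mathcal B(K)$. This correspondence respects inclusions and involutions, so it gives an equivariant map between the barycentric subdivisions of $X$ and $\mathcal B(K)$. Hence $\hchi(K)\ge d+2$.
\end{proof}

\section{A square complex for Post's correspondence problem}
\label{section:complex}

An \emph{instance} of the modified Post correspondence problem is a list of pairs of words $(\alpha_0,\beta_0),\dots,(\alpha_k,\beta_k)$ in the alphabet $\{0,1\}$. A \emph{solution} is a sequence of indices $i_1,\dots,i_c$, with $c\ge0$, such that
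\[
\alpha_0\alpha_{i_1}\cdots\alpha_{i_c}=\beta_0\beta_{i_1}\cdots\beta_{i_c}.
\]
The halting problem reduces to the existence of a solution \cite[Section 8.5]{hu}. In this section we fix an instance and construct an admissible complex $X$ from it.

\subsection{Tiles}

We need square tiles with colored sides, such that any two adjacent sides determine the tile. The relation of such tiles to nonpositive curvature is well known \cite{kp,wise2007}, and Lukkarila \cite{lukkarila} proved that tiling the plane by them is undecidable. We need a statement about finite rectangles instead. We obtain it from a linear rule, of the kind used in automata for lamplighter groups \cite{bdr}.

A \emph{basic tile} has the colors
\[
\text{west }a,\qquad\text{south }b,\qquad\text{east }a+b,\qquad\text{north }a-b,\qquad\text{where }a,b\in\mathbb F_3.
\]
Any two adjacent sides determine a basic tile. By induction the same holds for a \emph{row} of basic tiles with matching colors, whose south and north colors are words. A row of length zero is a single letter, which serves as both its west and its east color.

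For $j=1,2$ let $D_j$ be the oriented graph that consists of a directed path $s_j\to m_j\to t_j$ and several directed triangles through $m_j$, which are otherwise disjoint. We take $k+1$ triangles for $D_1$, numbered from $0$ to $k$, and one triangle for $D_2$. Assign a pair of words $(\alpha_e,\beta_e)$ over $\mathbb F_3$ to each arc $e$ of $D_1$ as follows. The arc $s_1m_1$ gets $(\alpha_0,\beta_0)$, and the arc $m_1t_1$ gets $(2,2)$. The first arc of the $i$th triangle gets $(\alpha_i,\beta_i)$, and its other two arcs get pairs of empty words.

\begin{definition}
Let $e$ be an arc of $D_1$ and $f$ an arc of $D_2$. An \emph{$(e,f)$-tile} is a pair of rows, called its \emph{layers}, of lengths $|\alpha_e|$ and $|\beta_e|$, subject to three conditions:
\begin{itemize}
\item if $e=s_1m_1$, the two west letters are equal;
\item if $f=s_2m_2$, both south words consist of zeros;
\item if $f=m_2t_2$, the north words are $\alpha_e$ and $\beta_e$.
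\end{itemize}
Its west and east colors lie in $\mathbb F_3^2$. Its south and north colors lie in $\mathbb F_3^{|\alpha_e|}\times\mathbb F_3^{|\beta_e|}$.

A \emph{correct rectangle} consists of a directed walk $e_1\dots e_p$ from $s_1$ to $t_1$, a directed walk $f_1\dots f_q$ from $s_2$ to $t_2$, and a tiling of the $p\times q$ rectangle with matching colors that has an $(e_i,f_l)$-tile in column $i$ and row $l$. Columns are counted from the west and rows from the south.
\end{definition}

For given $e$ and $f$, an $(e,f)$-tile is again determined by any two adjacent sides.

\begin{lemma}
\label{lemma:tiles}
A correct rectangle exists if and only if the instance has a solution.
\end{lemma}

\begin{proof}
The layers of a correct rectangle are two rectangles of basic tiles with the same west side and with zeros on the south side. These two sides determine all the tiles, so the narrower rectangle is an initial part of the wider one. Hence one of the north words $\alpha_{e_1}\cdots\alpha_{e_p}$ and $\beta_{e_1}\cdots\beta_{e_p}$ is a prefix of the other. Each contains the letter $2$ exactly once, at its end. So the words are equal, and we have a solution.

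Conversely, a solution gives a walk $e_1\dots e_p$ for which both words equal some $\omega\in\mathbb F_3^n$. A row of length $n$ with west letter $a$ and south word $b$ has the north word
\[
a\mathbf 1+(\Sigma-I)b,\qquad\text{where }\mathbf 1=(1,\dots,1)\text{ and }(\Sigma b)_i=b_1+\dots+b_{i-1}.
\]
So a rectangle with zero south side and west letters $a_1,\dots,a_q$ has the north word
\[
\sum_{l=1}^q a_l(\Sigma-I)^{q-l}\mathbf 1.
\]
For $0\le i<n$, the first nonzero entry of $\Sigma^i\mathbf 1$ is in position $i+1$. These vectors therefore form a basis of $\mathbb F_3^n$, and so do the vectors $(\Sigma-I)^i\mathbf 1$. Take a directed walk from $s_2$ to $t_2$ of length $q\ge n$, and choose the $a_l$ so that the north word is $\omega$. Using this rectangle for both layers gives a correct rectangle.
\end{proof}

\subsection{Markers}

To record labels and directions in undirected graphs, we use the standard device of attaching incomparable graphs, compare \cite{hn}. Order the vertices of $D_1\sqcup D_2$. For each of them choose a connected non-bipartite rooted graph $R_v$ of girth at least $8$, called a \emph{marker}, so that both the chromatic number and the odd girth strictly increase along the order. Such graphs exist by Erd\H os's theorem \cite{erdos}, and they can be found by exhaustive search. If $u\ne v$, then $R_u$ does not map to $R_v\bx K_2$, even after trees are attached to $R_v$.

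Let $r$ be the largest number of vertices of a marker, and put $\ell=4r+1$.

A \emph{labelled graph} is an oriented graph $D$ whose vertices are labelled by vertices of $D_1\sqcup D_2$. Let $D^\circ$ be obtained from $D$ by attaching to every vertex, at the root, a copy of the marker of its label. So $D^\circ$ has \emph{arcs} and \emph{marker edges}. Let $D^\sharp$ be the undirected graph obtained from $D^\circ$ by subdividing each arc into a path of length $\ell$. It has girth at least $8$. The graphs $D_j$ are labelled by the identity.

\begin{lemma}
\label{lemma:markers}
Let $D'$ and $D$ be labelled graphs, and let adjacent vertices of $D'$ have different labels. If $(D')^\sharp\to D^\sharp\bx K_2$, then there is a label-preserving homomorphism $D'\to D$ of the underlying undirected graphs.
\end{lemma}

\begin{proof}
Let $\psi$ be the given homomorphism followed by the projection to $D^\sharp$. This map does not increase distances. Let $R$ be the marker at a vertex $x$ of $D'$. The set $\psi(R)$ induces a connected subgraph $J$ with at most $r$ vertices, and $R\to J\bx K_2$. Since $R$ is not bipartite, $J$ is not a path. So $J$ meets a marker, attached at some vertex $x'$ of $D$, and $J$ lies in this marker with some pendant paths. By the choice of the markers, $x'$ has the same label as $x$. Moreover, $\psi(x)$ is within distance $2r$ of $x'$.

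If $x$ and $y$ are adjacent in $D'$, then $x'\ne y'$, and their distance in $D^\sharp$ is at most $\ell+4r<2\ell$. So they are adjacent in $D$.
\end{proof}

We also need a labelled graph $L_j$ that receives no directed walk from $s_j$ to $t_j$. It has the vertices $v^0$ and $v^1$, labelled by $v$, for each vertex $v$ of $D_j$, except that $s_j^0$ and $t_j^1$ are omitted. There is an arc $u^\sigma\to v^{\sigma'}$ whenever $u\to v$ is an arc of $D_j$ and $\sigma\le\sigma'$. The underlying graph of $L_j$ is connected, and there is no directed walk from $s_j^1$ to $t_j^0$.

\subsection{Definition of the complex}

Let $U_1$ be the multigraph obtained from $D_1^\circ$ by replacing each arc $e$ with parallel copies, one for each color in $\mathbb F_3^{|\alpha_e|}\times\mathbb F_3^{|\beta_e|}$. Let $U_2$ be obtained from $D_2^\circ$ by replacing each arc with parallel copies, one for each color in $\mathbb F_3^2$. We write $|U_1|\times|U_2|$ for the product square complex; its edges are \emph{horizontal} or \emph{vertical}.

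The square complex $Y$ has the same $1$-skeleton as $|U_1|\times|U_2|$, and it has squares of two kinds:
\begin{itemize}
\item all squares $e\times f$ of $|U_1|\times|U_2|$ in which $e$ or $f$ is a marker edge;
\item one square for each $(e,f)$-tile, attached along those copies of the four sides of $e\times f$ that carry the colors of the tile.
\end{itemize}
A horizontal edge and a vertical edge at a vertex lie in at most one common square, because two adjacent sides determine a tile. So $Y$ is nonpositively curved. It projects to $|D_1^\circ|\times|D_2^\circ|$. Subdivide every edge that lies above an arc into $\ell$ edges, and subdivide the squares accordingly. This gives a nonpositively curved complex $Y^\sharp$ above $|D_1^\sharp|\times|D_2^\sharp|$.

Let $Z$ be the $4$-fold cover of $Y^\sharp$ with the vertices $(y,i_1,i_2)$, where $i_1,i_2\in\mathbb Z/2$, in which horizontal edges change $i_1$ and vertical edges change $i_2$. It is connected, because $Y^\sharp$ is connected and has both horizontal and vertical odd cycles. Let $\tau$ change both $i_1$ and $i_2$. This is a free involution, and the projections give equivariant short maps
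\[
p_j:Z\to\widehat{D_j^\sharp},\qquad j=1,2.
\]

Let $N$ be the graph consisting of $L_1^\sharp$, $L_2^\sharp$, and a new vertex $o$ joined to $m_1^0$ and $m_2^0$ by paths of length $\ell$. Put $z=((m_1,m_2),0,0)\in Z$, and define
\[
X=Z\cup\widehat N,\qquad\text{where $(o,0)$ is glued to $z$ and $(o,1)$ is glued to $\tau z$.}
\]
Then $X$ is connected and nonpositively curved, and $X/\tau$ is the wedge of $Z/\tau$ and $N$. So
\begin{equation}
\label{equation:free-product}
\Gamma=\pi_1(X/\tau)=\Gamma_Z*\pi_1(N),\qquad\text{where }\Gamma_Z=\pi_1(Z/\tau)\subset\pi_1(Y).
\end{equation}
The part $Z$ will receive the products that come from correct rectangles. The part $\widehat N$ will receive a factor of any other product that could cause trouble.

\subsection{The two trees}

The following description is standard for complexes with horizontal and vertical edges \cite{wise2007}. The hyperplanes of $\widetilde Z$ dual to horizontal edges do not cross each other. So they are the edges of a tree $T_1$, whose vertices are the components of the vertical part of the $1$-skeleton. The hyperplanes dual to vertical edges give a tree $T_2$ in the same way. There are $\Gamma_Z$-equivariant short maps $q_j:\widetilde Z\to T_j$. By (C1), the map $(q_1,q_2)$ embeds $\widetilde Z$ as a subcomplex of $|T_1|\times|T_2|$ and preserves edge distances.

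The same construction for $Y$ gives trees $T_j^\circ$ with $\Gamma_Z$-invariant maps to $D_j^\circ$. The tree $T_j$ is obtained from $T_j^\circ$ by subdividing the edges above arcs. The map $p_j$ induces an antipodal graph homomorphism $T_j\to D_j^\sharp\times K_2$. In particular, odd elements of $\Gamma_Z$ exchange the two color classes of $T_j$, and even elements preserve them.

Orient the edges of $D_1^\sharp$, $D_2^\sharp$ and $N$, and lift these orientations to $\widetilde X$. They are $\Gamma$-invariant, and opposite sides of a square point the same way. So $X$ satisfies (A2), and $\Gamma_Z$ acts on $T_j$ without inverting edges. Hence each element is either \emph{elliptic} on $T_j$, fixing a vertex, or \emph{hyperbolic}, translating a line called its axis.

\begin{lemma}
\label{lemma:admissible}
Every nontrivial element of $\Gamma_Z$ is hyperbolic on $T_1$ or on $T_2$. The complex $X$ is admissible.
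\end{lemma}

\begin{proof}
An element that is elliptic on both trees has bounded orbits in the locally finite complex $\widetilde Z$. As the action is free, it has finite order, and so it is trivial.

Let $\gamma$ be hyperbolic on $T_j$. We claim that its translation length is at least $8$. If the axis has an edge above a subdivided arc, then it contains $\ell$ consecutive edges with distinct images in $D_j^\sharp$, and the translation length is at least $\ell$. Otherwise the axis lies above one marker. Say $j=1$. Above a marker edge $e$ the complex $Y$ is the product $e\times|U_2|$, so each vertex of $T_1$ has at most one incident edge above $e$. Therefore the axis projects to a periodic walk without backtracking in the marker, and the claim follows from the girth. As $q_j$ is short, $Z$ satisfies (A1).

A closed chain of at most four $\approx$-steps in $X$ either lies in $\widehat N$, which has girth at least $8$, or lies in $Z$ with some pendant paths attached. In both cases it is contractible. So $X$ satisfies (A1).
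\end{proof}

\section{Undecidability of multiplicativity}
\label{section:undecidable}

We keep the notation of Section~\ref{section:complex} and put $K=\Bor(X)$. This is a finite connected graph, and it can be computed from the instance.

\begin{theorem}
\label{theorem:main}
The graph $K$ is multiplicative if and only if the instance has no solution. Consequently, multiplicativity of finite connected graphs is undecidable, and in fact $\Pi^0_1$-complete.
\end{theorem}

The second claim follows from the first, since non-multiplicative graphs can be enumerated by searching for $G$ and $H$. We prove the two directions of the first claim separately.

\subsection{Instances with a solution}
\label{subsection:solvable}

A directed walk from $s_j$ to $t_j$ in $D_j$ may be viewed as a labelled directed path $I_j$.

\begin{lemma}
\label{lemma:paths}
For any instance and any such path, $I_j^\sharp$ does not map to $K$.
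\end{lemma}

\begin{proof}
Let $j=1$; the other case is symmetric. Let $D$ be the labelled graph obtained from $L_1\sqcup L_2\sqcup D_2$ by adding arcs from $m_2$ to $m_1^0$ and $m_2^0$. The map $p_2$ on $Z$ and the identity on $\widehat N$ give an equivariant short map $X\to\widehat{D^\sharp}$. By Example~\ref{example:prism},
\begin{equation}
\label{equation:prism}
K\to\Bor\bigl(\widehat{D^\sharp}\bigr)=D^\sharp\bx K_2.
\end{equation}
If $I_1^\sharp\to K$, then Lemma~\ref{lemma:markers} gives a label-preserving homomorphism $I_1\to D$. Its image lies in $L_1$, since no other vertex of $D$ has a label from $D_1$. It preserves directions, since in $I_1$ and $L_1$ the labels of the ends of an arc determine its direction. So we obtain a directed walk from $s_1^1$ to $t_1^0$, which is impossible.
\end{proof}

Suppose the instance has a solution. By Lemma~\ref{lemma:tiles} there is a correct rectangle. Let $I_1$ and $I_2$ be its two paths, and put $G=I_1^\sharp$ and $H=I_2^\sharp$.

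The tiling is a cellular map $|I_1|\times|I_2|\to Y$. Extend it to $|I_1^\circ|\times|I_2^\circ|$ by keeping the colors constant along the markers; the additional squares go to squares of the first kind. After subdivision we get a map $\theta:|G|\times|H|\to Y^\sharp$ that takes squares onto squares.

An edge of the categorical product $G\times H$ joins opposite corners of a square of $|G|\times|H|$. If $y$ and $y'$ are opposite corners of a square of $Y^\sharp$, then
\[
(y,0,0)\approx(y',1,1)=\tau(y',0,0).
\]
Hence $(u,v)\mapsto(\theta(u,v),0,0)$ is a homomorphism $G\times H\to K$. By Lemma~\ref{lemma:paths} neither factor maps to $K$, so $K$ is not multiplicative.

\subsection{Instances without a solution}

Suppose now that $K$ is not multiplicative. We will find a correct rectangle, which by Lemma~\ref{lemma:tiles} finishes the proof. Take connected non-bipartite graphs $G$ and $H$ that do not map to $K$, with $G\times H\to K$. Let $\Phi$ and $\rho$ be given by Lemma~\ref{lemma:lift}, and let $E$, $A$, $B$ be as in \eqref{equation:groups}.

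\smallskip
\emph{Step 1: reduction to $Z$.}
In the free product \eqref{equation:free-product} the factor $\pi_1(N)$ is free. So an element that is not conjugate into $\Gamma_Z$ has a cyclic centralizer. Also, $\Gamma_Z\cap g\Gamma_Zg^{-1}=1$ for $g\notin\Gamma_Z$. For both facts see \cite[Section 4.1]{mks}.

By Lemma~\ref{lemma:centralizer}, the groups $A$ and $B$ are nontrivial, and a nontrivial element of one of them, say of $A$, is conjugate into $\Gamma_Z$. Composing $\Phi$ with a deck transformation, we may assume that it lies in $\Gamma_Z$. Then $B\subset\Gamma_Z$, because $B$ centralizes this element. Next, $E\subset\Gamma_Z$, because $E$ normalizes $B$.

The complex $\widetilde X$ consists of $\widetilde Z$ and branches attached to it at single vertices. Collapsing the branches is a $\Gamma_Z$-equivariant short retraction. So we may assume that $\Phi$ takes values in $\widetilde Z$.

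\smallskip
\emph{Step 2: invariant subtrees.}
Let $S\subset T_j$ be an $E$-invariant subtree. Composing $q_j\circ\Phi$ with the nearest point projection to $S$ gives an equivariant short map $P\to S$. Suppose there is also an $E$-invariant graph homomorphism $S\to N$. Together with the $2$-coloring of $S$ it gives an antipodal short map $S\to\widehat N\subset X$. Then Lemma~\ref{lemma:factor} applies with $C=S$. As neither $G$ nor $H$ maps to $K$, we conclude:
\begin{itemize}
\item[$(*)$] If $A$ or $B$ acts trivially on $S$, or if $S$ is a line on which $E$ acts by translations, then there is no $E$-invariant homomorphism $S\to N$.
\end{itemize}

We will use two standard facts about actions on trees \cite{cm}. First, an element that commutes with a hyperbolic element $a$ preserves the axis of $a$ and its direction. So it has the same axis if it is hyperbolic, and it fixes this axis pointwise if it is elliptic. Second, if a group contains hyperbolic elements, then the union of their axes is a subtree.

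\smallskip
\emph{Step 3: $A$ and $B$ do not both have hyperbolic elements on the same tree.}
Suppose they do, on $T_j$. Then all these hyperbolic elements have a common axis $S$. It is $E$-invariant, because $A$ is normal in $E$. An odd element of $E$ fixes no vertex and inverts no edge, so it acts on $S$ as a translation, by an odd distance. Odd elements generate $E$. Hence $E$ acts on $S$ by the translations through the multiples of an odd number $d$.

A segment of $S$ of length $d$ projects to a closed walk in $D_j^\sharp$, so $d$ is at least the odd girth of $D_j^\sharp$. Since $\ell>r$, a shortest odd cycle of $D_j^\sharp$ lies in a marker, and this marker also occurs in $N$. So $N$ has a closed walk of length $d$. Wrapping $S$ around it gives an $E$-invariant homomorphism $S\to N$, contrary to $(*)$.

\smallskip
\emph{Step 4: a product of trees.}
By Step 3 and Lemma~\ref{lemma:admissible}, after exchanging $G$ and $H$ if necessary, $A$ has hyperbolic elements on $T_1$ and none on $T_2$, while $B$ has hyperbolic elements on $T_2$ and none on $T_1$. Let $S_1\subset T_1$ be the union of the axes of elements of $A$, and let $S_2\subset T_2$ be the union of the axes of elements of $B$. These are $E$-invariant subtrees. The group $B$ acts trivially on $S_1$, and $A$ acts trivially on $S_2$.

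We claim that $|S_1|\times|S_2|\subset\widetilde Z$. Let $e$ be an edge on the axis of $a\in A$, let $f$ be an edge on the axis of $b\in B$, and let $x$ be any vertex of $\widetilde Z$. The projection of $q_1(a^ib^lx)$ to the axis of $a$ does not depend on $l$, and it tends to the two ends of that axis as $i\to\pm\infty$. Likewise, the projection of $q_2(a^ib^lx)$ to the axis of $b$ does not depend on $i$, and it tends to the two ends as $l\to\pm\infty$. So all four intersections of the halfspaces of the hyperplanes $e$ and $f$ are nonempty. By (C2) they cross, that is, the square $e\times f$ lies in $\widetilde Z$. This proves the claim.

Being a union of lines, $S_j$ is the subdivision of a subtree $S_j^\circ\subset T_j^\circ$. Thus
\begin{equation}
\label{equation:product}
|S_1^\circ|\times|S_2^\circ|\subset\widetilde Y.
\end{equation}

\smallskip
\emph{Step 5: directed walks.}
Call a walk in $S_j^\circ$ \emph{forward} if it never traverses an edge above an arc against the direction of that arc. We claim that for $j=1,2$ some forward walk leads from a vertex above the marker $R_{s_j}$ to a vertex above the marker $R_{t_j}$.

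Suppose there is no such walk. For a vertex $x$ of $S_j^\circ$, put $\sigma(x)=1$ if a forward walk leads to $x$ from a vertex above $R_{s_j}$, and put $\sigma(x)=0$ otherwise. The function $\sigma$ is $E$-invariant. It is constant along marker edges and does not decrease along arcs. It equals $1$ above $R_{s_j}$ and $0$ above $R_{t_j}$.

Send a vertex $x$ above $R_v$ to the corresponding vertex of the marker attached at $v^{\sigma(x)}$. By the properties of $\sigma$, this is an $E$-invariant homomorphism $S_j^\circ\to L_j^\circ$ that takes edges above arcs to arcs and the other edges to marker edges. After subdivision it becomes an $E$-invariant homomorphism $S_j\to L_j^\sharp\subset N$. This contradicts $(*)$.

\smallskip
\emph{Step 6: the rectangle.}
By \eqref{equation:product}, the product of the two walks from Step 5 is a rectangle mapped to $Y$, square onto square. The arcs below the $j$th walk form a directed walk from $s_j$ to $t_j$. In a square of the first kind, opposite sides that lie above an arc have the same color. So we may delete all rows and columns that lie above marker edges, and the remaining tiles still match. They form a correct rectangle. This completes the proof of Theorem~\ref{theorem:main}. \qed

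\subsection{Some consequences}

\begin{corollary}
There is no computable function $F$ such that every non-multiplicative graph with $n$ vertices violates \eqref{equation:mult} for some $G$ and $H$ with at most $F(n)$ vertices. If ZFC is consistent, then there is a multiplicative graph whose multiplicativity cannot be proved in ZFC.
\end{corollary}

\begin{proof}
A computable bound would decide multiplicativity by a finite search. If every multiplicative graph were provably so, we could decide it by searching for a proof and for a counterexample at the same time. By consistency only one of the searches could succeed.
\end{proof}

The graphs in Theorem~\ref{theorem:main} have large chromatic number, but this is not essential.

\begin{corollary}
\label{corollary:cycles}
For every odd $m\ge3$, multiplicativity is undecidable among the graphs that map to the cycle $C_m$. In particular, it is undecidable among $3$-colorable graphs.
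\end{corollary}

\begin{proof}
For odd $i$, let $\Omega_i$ be the right adjoint of the $i$th walk power of graphs. It is an explicit operation on finite graphs, and we use two of its known properties. First, $\Omega_i(K)$ is multiplicative if and only if $K$ is \cite{tardif2005,wrochna2019}. Second, if there is an equivariant map $\mathcal B(K)\to\mathcal B(K')$, then $\Omega_i(K)\to K'$ for some odd $i$ \cite{wrochna2019}. Such an $i$ can then be found by search. So it suffices to map $\mathcal B(K)$ equivariantly to $\mathcal B(C_m)$ for the graphs $K$ of Theorem~\ref{theorem:main}.

By \eqref{equation:prism}, $K\to\Bor(\widehat Q)$ for a graph $Q$ of girth at least $8$. Send the vertices $(x,1)$ and $(x,2)$ of $\mathcal B(\Bor(\widehat Q))$ to $x$ and $\tau x$. The vertices of a simplex go to a set of diameter at most $2$ in $\widehat Q$. The shortest paths between the points of this set lie in a ball of radius $3$, so by the girth they form a tree. These trees depend on the simplex monotonically and equivariantly. Hence the map extends, skeleton by skeleton, to an equivariant map $\mathcal B(\Bor(\widehat Q))\to\widehat Q$. Finally, $\widehat Q$ is free and one-dimensional, so it maps equivariantly to the connected space $\mathcal B(C_m)$.
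\end{proof}

Following \cite{tw}, call $K$ \emph{strongly multiplicative} if, for connected graphs $G$ and $H$ with odd cycles $C\subset G$ and $C'\subset H$, a homomorphism $(G\times C')\cup(C\times H)\to K$ implies $G\to K$ or $H\to K$.

\begin{corollary}
\label{corollary:strong}
There are connected multiplicative graphs that are not strongly multiplicative.
\end{corollary}

\begin{proof}
Take an instance without a solution, so that $K$ is multiplicative. Let $I_j$ be the path $s_j\to m_j\to t_j$, and put $G=I_1^\sharp$ and $H=I_2^\sharp$. By Lemma~\ref{lemma:paths}, neither maps to $K$. Choose odd cycles $C\subset G$ and $C'\subset H$ inside markers, and choose any lifts $I_j^\circ\to U_j$. The product of the lifts takes all squares of $(|I_1^\circ|\times|C'|)\cup(|C|\times|I_2^\circ|)$ to squares of $Y$ of the first kind. As in Section~\ref{subsection:solvable}, this gives a homomorphism $(G\times C')\cup(C\times H)\to K$.
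\end{proof}

\end{document}
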